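\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hx}{\widehat{x}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\de}{\mathrm{d}}
\newcommand{\normal}{\mathsf{N}}
\newcommand{\m}{\mathsf{m}}
\newcommand{\Gauss}{\mbox{\normalfont\scshape Gauss}}
\newcommand{\rad}{\operatorname{rad}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]

\title{Compressed Sensing with the Best Possible Matrix:\\
Sharp Constants for the Gel'fand Widths of $\ell_p$-balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An unknown vector $x_0$ in the unit $\ell_p$ ball of $\R^N$ is to be
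reconstructed from $n<N$ linear measurements $y=Ax_0$. Both the matrix and the
reconstruction rule may be designed freely, and the criterion is worst-case
Euclidean error. The order of the optimal error, and of the closely related
Gel'fand width, was found by Kashin, Garnaev and Gluskin more than forty years
ago. Their theorems leave a constant factor undetermined. They therefore leave
open whether a carefully designed matrix can beat a random one.

We determine the constant under strong undersampling. For $p=1$, the Gel'fand
width and the minimax error are both
\[
\sqrt{2\log(N/n)/n}\cdot(1+o(1))
\]
when $n/N\to0$ and $N=n^{1+o(1)}$. For $1<p<2$, with $q=p/(p-1)$ and $Z$ standard
normal, both are $(\E|Z|^q)^{1/q}N^{1/q}n^{-1/2}(1+o(1))$ whenever this
expression and $n/N$ tend to zero. In both cases a matrix with iid Gaussian
entries is asymptotically optimal among all matrices. For $1<p<2$ the LASSO,
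with an explicit penalty, is an asymptotically optimal reconstruction rule.

The lower bounds follow from one deterministic inequality. It says that for
every matrix there is a sparse vector whose interference, measured by a convex
penalty, is essentially at least that of Gaussian noise. We construct this vector one entry
at a time, using leverage scores to choose the entries and the heat equation to
track the penalty.
\end{abstract}

\section{Introduction}

A compressed sensing system has two parts: an $n\times N$ matrix $A$ with $n<N$,
which produces the data
\begin{equation}
y=Ax_0,
\end{equation}
and a rule $\hx:\R^n\to\R^N$, which estimates $x_0$ from $y$. The object $x_0$
is assumed compressible. As in \cite{Don06}, we express this by membership in
the ball $B_p^N=\{x\in\R^N:\|x\|_p\le1\}$.

For Gaussian matrices, the performance of such systems can be computed exactly.
Donoho, Johnstone, Maleki and Montanari \cite{DJMM11} evaluated the minimax risk
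of the LASSO over $\ell_p$ balls with $0<p\le1$. For the unit $\ell_1$ ball, with
$n/N\to0$ slowly, they obtained the root mean square error
$\sqrt{2\log(N/n)/n}$.

For arbitrary matrices the benchmark is the Gel'fand width, and this has been
known only up to a constant factor \cite{Kas77,GG84,Glu81,Glu83}. Section 10.3
of \cite{DJMM11} compares the two theories. It gives the lower bound
$\sqrt{\log(N/n)/(4en)}$ for the width associated with a Gaussian matrix, notes
that this is not far from the LASSO formula, and suggests that statistical
calculations may have geometric content.

We show that in this regime $\sqrt{2\log(N/n)/n}$ is, asymptotically, the
Gel'fand width itself. It is also the smallest worst-case error that any matrix
and any reconstruction rule can achieve. We obtain the corresponding constants
for $1<p<2$ as well. Earlier work is discussed in Section~\ref{sec:previous}.

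\subsection{Problem Formulation and Main Formulas}

Throughout, $1\le p<2$ and $1/p+1/q=1$. We write $L=\log(N/n)$, with natural
logarithms, and $Z\sim\normal(0,1)$. The notation $A\sim\Gauss(n,N)$ means that
$A$ is $n\times N$ with iid $\normal(0,1/n)$ entries.

\begin{definition}
The {\bf kernel radius} and the {\bf optimal worst-case error} of a matrix
$A\in\R^{n\times N}$ are
\[
d_p(A)=\max_{z\in B_p^N\cap\ker A}\|z\|_2,\qquad
R_p(A)=\inf_{\hx}\ \sup_{x_0\in B_p^N}\|\hx(Ax_0)-x_0\|_2 ,
\]
where $\hx$ ranges over all maps $\R^n\to\R^N$. The {\bf Gel'fand width} and the
{\bf minimax error} are
\[
d_p(n,N)=\inf_A d_p(A),\qquad R_p(n,N)=\inf_A R_p(A).
\]
\end{definition}

The objects $z$ and $-z$ give the same data when $z\in\ker A$, so
$d_p(A)\le R_p(A)$. Choosing any point of $B_p^N$ consistent with the data gives
$R_p(A)\le2d_p(A)$.

Let $F$ be the row space of $A$. By the Hahn--Banach theorem,
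\begin{equation}\label{eq:duality}
\min_{w\in x+F}\|w\|_q=\max_{z\in B_p^N\cap\ker A}\langle x,z\rangle,
\qquad\text{hence}\qquad
d_p(A)=\max_{\|x\|_2\le1}\ \min_{w\in x+F}\|w\|_q .
\end{equation}
Thus $d_p(n,N)$ is also the Kolmogorov $n$-width of the Euclidean ball in
$\ell_q^N$.

The classical theorems state that, for $n\le N/2$,
\[
d_1(n,N)\asymp\min\Big\{1,\sqrt{\frac{L}{n}}\Big\},\qquad
d_p(n,N)\asymp_p\min\Big\{1,\frac{N^{1/q}}{\sqrt n}\Big\}\quad(1<p<2).
\]
Theorem~\ref{thm:one} shows that if $n/N\to0$ and $N=n^{1+o(1)}$, then
\begin{equation}\label{eq:preview1}
d_1(n,N)\sim R_1(n,N)\sim\sqrt{\frac{2\log(N/n)}{n}}\, .
\end{equation}
Here $\sim$ means that the ratio tends to one. Theorem~\ref{thm:p} shows that if
$1<p<2$ is fixed, $n/N\to0$ and $N^{1/q}/\sqrt n\to0$, then
\begin{equation}\label{eq:previewp}
d_p(n,N)\sim R_p(n,N)\sim\big(\E|Z|^q\big)^{1/q}\,\frac{N^{1/q}}{\sqrt n}\, .
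\end{equation}

The upper bounds on the widths, with these constants, follow from the work of
Gordon \cite{Gor88}. Our main contribution is the matching lower bounds, which
hold for every matrix. We also remove the factor $2$ between the width and the
minimax error.

\subsection{Interpretation: Gaussian Interference is Unavoidable}

A theme of \cite{DJMM11} is that undersampling with a Gaussian matrix acts like
additive Gaussian noise. The simplest instance concerns the vector
$w=x-A^TAx$. If $A\sim\Gauss(n,N)$ and $\|x\|_2^2=n$, the entries of $w$ look like
a standard normal sample. This vector belongs to the coset $x+F$ in
\eqref{eq:duality}. We regard every member of that coset as a possible
\emph{interference} pattern for $x$.

One might hope to design $A$ so that every coset contains a vector with lighter
tails. For $x=\sqrt n\,e_i$ this is possible: when the columns of $A$ form an
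equiangular tight frame, all entries of $x-A^TAx$ have modulus at most $1$.
Theorem~\ref{thm:interference} shows that the advantage is lost once $x$ may
have many nonzero entries. This is why the Gaussian quantile $\sqrt{2L}$ and the
Gaussian moment $\E|Z|^q$ appear in \eqref{eq:preview1} and \eqref{eq:previewp},
although the definition of the width involves no randomness.

\subsection{Complements and Limitations}

Section~\ref{sec:fixed} treats a fixed ratio $n/N\to\delta$. There the lower
bound is a critical threshold from the theory of soft thresholding. It
determines the least distortion of a subspace of $\ell_1^N$ of codimension
$\delta N$, up to a factor that tends to one as $\delta\to0$.

For $p=1$, the upper bound is proved whenever $L\to\infty$ and $L=o(n)$, but the
sharp lower bound only when $L=o(\log n)$. This includes the regime of slowly
vanishing $n/N$ studied in \cite{DJMM11}. It does not include $N=n^2$, for
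example. We do not determine the constant for $p<1$.

\section{Scalar and Gaussian Preliminaries}

\subsection{Penalties and barriers}

For a differentiable convex function $f$ on $\R$, put
\[
D_f(b,a)=f(b)-f(a)-f'(a)(b-a)\ge0 .
\]

\begin{definition}
For $\beta\ge1$, the {\bf penalty class} $\cU_\beta$ consists of the even,
nonnegative $C^2$ functions $u$ on $\R$ such that
\[
0<u''\le1,\qquad u''(b)\le e^{\beta|b-a|}\,u''(a)\quad\text{for all }a,b\in\R .
\]
\end{definition}

\begin{lemma}\label{lem:scalar}
Let $u\in\cU_\beta$, $0<\eps<1$ and $a,b\in\R$. Put $c=u''(a)$.
\begin{enumerate}
\item[(i)] If $|z|\le\eps c/\beta$, then
$\displaystyle z(b-a)\le D_u(b,a)+\frac{z^2}{2(1-\eps)c}$.
\item[(ii)] $u''(b)\le e^{\eps}\big(c+2\beta^2\eps^{-2}D_u(b,a)\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta=|b-a|$. By Taylor's formula,
\[
D_u(b,a)\ge c\int_0^\Delta(\Delta-r)e^{-\beta r}\,\de r
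=c\beta^{-2}\psi(\beta\Delta),\qquad \psi(r)=e^{-r}-1+r .
\]
For $0\le\alpha<1$ we have
\[
\sup_{r\ge0}\,\{\alpha r-\psi(r)\}=\alpha+(1-\alpha)\log(1-\alpha)
=\sum_{k\ge2}\frac{\alpha^k}{k(k-1)}\le\frac{\alpha^2}{2(1-\alpha)} .
\]
Taking $\alpha=\beta|z|/c$ gives (i).

If $\Delta\le\eps/\beta$, then $u''(b)\le e^\eps c$. Otherwise, keep only the
part of Taylor's integral within distance $\eps/\beta$ of $b$. This gives
$D_u(b,a)\ge e^{-\eps}u''(b)\,\eps^2/(2\beta^2)$. In both cases (ii) holds.
\end{proof}

The Gaussian smoothing of a penalty is
\[
u_t(a)=\E\,u(a+\sqrt t\,Z),\qquad t\ge0 .
\]

\begin{lemma}\label{lem:heat}
If $u\in\cU_\beta$, then $u_t\in\cU_\beta$ for all $t\ge0$. For
$0\le\theta\le t$ and $a\in\R$,
\[
u_t(a)-u_{t-\theta}(a)\le\frac\theta2\,e^{\beta\sqrt\theta}\,u_t''(a).
\]
\end{lemma}

\begin{proof}
The first claim follows from $u_t''(a)=\E\,u''(a+\sqrt tZ)$. For
$r\in[t-\theta,t]$, Jensen's inequality gives
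\[
u_t''(a)=\E\,u_r''(a+\sqrt{t-r}\,Z)\ge u_r''(a)\,\E\,e^{-\beta\sqrt\theta|Z|}
\ge e^{-\beta\sqrt\theta}u_r''(a).
\]
Now integrate the heat equation $\partial_ru_r=u_r''/2$ over $[t-\theta,t]$.
\end{proof}

Lemma~\ref{lem:scalar}(i) applies only to small $z$. The next notion handles
the remaining values.

\begin{definition}
Let $1\le p<2$ and $K\ge1$. A {\bf barrier of type $(p,K)$} is a pair
$(I,\omega)$, where $I\subseteq\R$ is a closed interval containing $0$, the
function $\omega:\R\to[0,\infty)$ is convex and differentiable, and
\begin{equation}\label{eq:barrier}
z(b-a)\le D_\omega(b,a)+K|z|^p\qquad\text{for all }a,b\in I,\ z\in\R .
\end{equation}
\end{definition}

We use two examples.
\begin{itemize}
\item {\bf Box barrier.} The pair $I=[-\tau,\tau]$, $\omega=0$ has type
$(1,\max\{1,2\tau\})$.
\item {\bf Power barrier.} Let $1<p<2$, $I=\R$ and $\omega(a)=\gamma|a|^q$ with
$\gamma>0$. Since $q>2$, we have
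$|\omega'(b)-\omega'(a)|\ge q\gamma'|b-a|^{q-1}$, where
$\gamma'=2^{2-q}\gamma$. Hence $D_\omega(b,a)\ge\gamma'|b-a|^q$. Comparing $|z|$
with $\gamma'|b-a|^{q-1}$ shows that
\[
|z|\,|b-a|\le\max\big\{\gamma'|b-a|^q,\ (\gamma')^{1-p}|z|^p\big\}.
\]
So this pair has type $(p,\max\{1,(\gamma')^{1-p}\})$.
\end{itemize}

\subsection{Soft thresholding and Gaussian matrices}

The risk of soft thresholding at level $\tau\ge0$, when the signal is zero, is
\[
\m(\tau)=\E(|Z|-\tau)_+^2=2\int_0^\infty r^2\phi(\tau+r)\,\de r ,
\]
where $\phi$ is the standard normal density. This function decreases
continuously and strictly from $1$ to $0$. The integral shows that
\begin{equation}\label{eq:m}
\m(\tau)\le e^{-\tau^2/2},\qquad
\m(\tau)\sim4\tau^{-3}\phi(\tau)\quad\text{as }\tau\to\infty .
\end{equation}

The following standard facts are needed only for the upper bounds. For a
nonempty compact set $X\subset\R^N$, let $\rad(X)=\max_{x\in X}\|x\|_2$ and
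$\ell_*(X)=\E\max_{x\in X}\langle g,x\rangle$, where $g$ is a standard Gaussian
vector.

\begin{enumerate}
\item[(G1)] \emph{Concentration} \cite{DS01}. An $n^{-1/2}$-Lipschitz function of
a standard Gaussian vector exceeds its mean by more than $t\ge0$ with
probability at most $e^{-nt^2/2}$.
\item[(G2)] \emph{Gordon's inequalities} \cite{Gor85,Gor88}. Let
$A\sim\Gauss(n,N)$ and $t\ge0$. With probability at least $1-e^{-nt^2/2}$,
\[
\max_{x\in X}\|Ax\|_2\le\ell_*(X)/\sqrt n+(1+t)\rad(X).
\]
If $X$ lies in the unit sphere, then with probability at least $1-e^{-nt^2/2}$,
\[
\min_{x\in X}\|Ax\|_2\ge\sqrt{1-1/n}-\ell_*(X)/\sqrt n-t .
\]
\item[(G3)] \emph{Tall matrices.} Let $G$ be $n\times k$, $k\le n$, with iid
$\normal(0,1/n)$ entries. Then $\E\,\sigma_{\min}(G)\ge1-\sqrt{k/n}$ \cite{DS01}.
Write $G=QW$, where $Q$ has orthonormal columns and $W$ is upper triangular with
positive diagonal. The variables $\sqrt n\,W_{ab}$, $a\le b$, are independent.
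They are standard normal for $a<b$, and have the $\chi_{n-a+1}$ distribution for
$a=b$. This is Bartlett's decomposition \cite{Mui82}.
\end{enumerate}

Splitting $g$ into its soft-thresholded part and a part bounded by $\tau$ gives,
for $s\ge1$ and $\tau\ge0$,
\begin{equation}\label{eq:width}
\ell_*\big(\{x:\|x\|_2=1,\ \|x\|_1\le s\}\big)\le\tau s+\sqrt{N\,\m(\tau)} .
\end{equation}

\section{The Interference of an Arbitrary Matrix}\label{sec:interference}

\subsection{Main Result}

\begin{theorem}\label{thm:interference}
Let $1\le n<N$ and $0<\eps\le1/12$. Let $u\in\cU_\beta$, and let $(I,\omega)$ be
a barrier of type $(p,K)$. Put
\begin{equation}
s_0=\Big[\frac K\eps\Big(\frac Nn\Big)^{p-1}\Big]^{1/(2-p)},\qquad
s_1=\frac{\eps^{3/2}\sqrt n}{\beta},
\end{equation}
and assume that
\begin{equation}\label{eq:scales}
\log\frac{s_1}{s_0}\ge\frac{K\beta}{(2-p)\,\eps^2} .
\end{equation}
Then for every subspace $F\subset\R^N$ of dimension at most $n$ there is a vector
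$x$, with $\|x\|_2^2\le n$ and at most $n/s_0^2$ nonzero entries, such that every
$w\in(x+F)\cap I^N$ satisfies
\begin{equation}\label{eq:interference}
\frac1N\sum_{j=1}^N\big[u(w_j)+\omega(w_j)\big]\ \ge\
\E\,u\big(\sqrt{1-11\eps}\,Z\big)-\frac{n}{2N} .
\end{equation}
\end{theorem}

The set $(x+F)\cap I^N$ is allowed to be empty. In the application to $p=1$, its
emptiness is what we will deduce.

\subsection{Interpretation}

The first term on the right of \eqref{eq:interference} is essentially the
average penalty of a standard normal sample. The second is small under strong
undersampling. Some barrier is necessary. Without one, the choice $w=x$ would
have average penalty at most $u(0)+n/(2N)$.

The proof adds spikes $\pm se_i$ to $x$ one at a time. The spikes still to be
added are represented by Gaussian noise of variance $t$, so the current penalty
is $u_t$. Let $w$ be the best vector in the current coset, and let
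$\Gamma=\sum_ju_t''(w_j)$. Because $\dim F\le n$, some coordinate direction has
stiffness at least about $\Gamma/n-1$. A spike of height $s$ in that direction
raises the minimal penalty by about $(\Gamma/n-1)s^2/2$ or more. Reducing $t$ by $s^2/n$
lowers it by about $\Gamma s^2/(2n)$. The unknown quantity $\Gamma$ cancels, and
the net loss over all steps is at most $n/2$.

The difficulty is that the spikes must be large for the barrier to act on them,
so a second-order expansion need not be valid. We resolve this by choosing $s$
as well as $i$. Each coordinate can spoil the expansion only for a limited range
of $\log s$, and condition \eqref{eq:scales} provides enough room to find a good
height.

\subsection{Proof of Theorem \ref{thm:interference}}

We first find a stiff direction.

\begin{lemma}\label{lem:leverage}
Let $\dim F\le n$, $c_1,\dots,c_N\in(0,1]$, $S\subset\{1,\dots,N\}$ and
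$\kappa>0$. Suppose that $\sum_{j\notin S}c_j\ge n(\kappa+1)$. Then there are
$i\notin S$ and $v\in F^\perp$ with
\[
v_i=1,\qquad\sum_{j\ne i}\frac{v_j^2}{c_j}\le\frac1\kappa .
\]
\end{lemma}

\begin{proof}
Let $C=\operatorname{diag}(c_j)$, and let $P$ be the orthogonal projection onto
$C^{1/2}F$. The leverage scores $P_{jj}$ are nonnegative and sum to at most $n$.
Hence some $i\notin S$ has $P_{ii}\le c_i/(\kappa+1)<1$.

The vector $f=e_i-Pe_i$ is orthogonal to $C^{1/2}F$. It satisfies
$f_i=1-P_{ii}$ and $\sum_{j\ne i}f_j^2=P_{ii}(1-P_{ii})$. Put
$v=C^{1/2}f/(\sqrt{c_i}\,f_i)$. Then $v\in F^\perp$, $v_i=1$, and
\[
\sum_{j\ne i}\frac{v_j^2}{c_j}=\frac{P_{ii}/c_i}{1-P_{ii}}
\le\frac{1/(\kappa+1)}{1-1/(\kappa+1)}=\frac1\kappa .\qedhere
\]
\end{proof}

Under the hypotheses of the theorem, define
\[
\Phi_t(w)=\sum_{j=1}^N\big[u_t(w_j)+\omega(w_j)\big],\qquad
V(x,t)=\min\big\{\Phi_t(w):w\in(x+F)\cap I^N\big\},
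\]
with $V(x,t)=+\infty$ if the set is empty. Otherwise the minimum is attained,
because $u_t$ is even and strictly convex, hence coercive. Put $\rho=1-10\eps$.

\begin{lemma}[One step]\label{lem:step}
Suppose that $x$ has support $S$ with $|S|\le\eps n$, that $t>0$, and that
$V(x,t)<\infty$. Then there are $i\notin S$ and $s\in[s_0,s_1]$ such that, with
$\theta=\min\{t,\rho s^2/n\}$,
\[
\max_{\pm}V(x\pm se_i,\,t-\theta)\ge V(x,t)-\frac{s^2}{2} .
\]
\end{lemma}

\begin{proof}
Let $w$ attain $V(x,t)$, and set
\[
c_j=u_t''(w_j),\qquad\Gamma=\sum_jc_j,\qquad
\kappa=\Big(\frac\Gamma n-1-\eps\Big)_+\le\frac Nn .
\]
For $w'\in I^N$ put
\[
D(w')=\Phi_t(w')-\Phi_t(w)-\langle\nabla\Phi_t(w),w'-w\rangle
=\sum_j\big[D_{u_t}(w_j',w_j)+D_\omega(w_j',w_j)\big].
\]

\medskip\noindent{\bf Choice of the spike.} We claim that there are $i\notin S$
and $s\in[s_0,s_1]$ such that, for both signs,
\begin{equation}\label{eq:gain}
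D(w')\ge(1-6\eps)\frac{\kappa s^2}{2}\qquad
\text{for all }w'\in(x\pm se_i+F)\cap I^N .
\end{equation}
If $\kappa=0$, any choice works. Suppose $\kappa>0$. Then
$\sum_{j\notin S}c_j\ge\Gamma-\eps n=n(\kappa+1)$, so Lemma~\ref{lem:leverage}
provides $i$ and $v$. For $s>0$ let
\[
H(s)=\{j\ne i:\ \kappa s|v_j|>\eps c_j/\beta\}.
\]
An index $j\ne i$ with $v_j\ne0$ lies in $H(s)$ exactly when
$s>\eps c_j/(\beta\kappa|v_j|)$. Integrating term by term gives
\begin{equation}\label{eq:average}
\int_0^\infty\frac1{s^2}\sum_{j\in H(s)}(\kappa s|v_j|)^p\,\frac{\de s}{s}
=\frac1{2-p}\sum_{j\ne i}\kappa^2v_j^2\Big(\frac{\beta}{\eps c_j}\Big)^{2-p}
\le\frac{\beta\kappa}{(2-p)\eps} .
\end{equation}
The inequality uses $\beta/(\eps c_j)\ge1$, $2-p\le1$ and
Lemma~\ref{lem:leverage}. By \eqref{eq:average} and \eqref{eq:scales}, some
$s\in[s_0,s_1]$ satisfies the first of the two inequalities
\begin{equation}\label{eq:heavy}
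K\sum_{j\in H(s)}(\kappa s|v_j|)^p\le\eps\kappa s^2,\qquad
K(\kappa s)^p\le\eps\kappa s^2 .
\end{equation}
The second holds because $s\ge s_0$ and $\kappa\le N/n$.

Now let $w'\in(x\pm se_i+F)\cap I^N$, and put $z=\pm\kappa sv$ with the same
sign. Since $w'-w\in\pm se_i+F$ and $v\perp F$,
\[
\kappa s^2=\sum_jz_j(w_j'-w_j).
\]
Apply \eqref{eq:barrier} to the terms with $j\in H(s)\cup\{i\}$, and
Lemma~\ref{lem:scalar}(i) to the others. With \eqref{eq:heavy}, this gives
\[
\kappa s^2\le D(w')+2\eps\kappa s^2
+\frac{\kappa^2s^2}{2(1-\eps)}\sum_{j\ne i}\frac{v_j^2}{c_j}
\le D(w')+2\eps\kappa s^2+(1+2\eps)\frac{\kappa s^2}{2},
\]
which is \eqref{eq:gain}.

\medskip\noindent{\bf Cost of reducing $t$.} If either value
$V(x\pm se_i,t-\theta)$ is infinite, we are done. Otherwise let $w^\pm$ attain
these values. Since $s\le s_1$ and $\eps\le1/12$,
\[
\beta^2\theta\le\rho\eps^3,\qquad
\rho e^{2\eps}\le(1-10\eps)(1+3\eps)\le1-7\eps .
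\]
Lemma~\ref{lem:heat} and Lemma~\ref{lem:scalar}(ii) therefore give
\begin{align}
\Phi_t(w^\pm)-\Phi_{t-\theta}(w^\pm)
&\le\frac\theta2\,e^\eps\sum_ju_t''(w_j^\pm)
\le\frac\theta2\,e^{2\eps}\Big(\Gamma+\frac{2\beta^2}{\eps^2}D(w^\pm)\Big)
\notag\\
&\le(1-7\eps)\frac{\Gamma s^2}{2n}+\eps D(w^\pm).\label{eq:loss}
\end{align}

\medskip\noindent{\bf Averaging over the sign.} The midpoint of $w^+$ and $w^-$
lies in the convex set $(x+F)\cap I^N$, over which $w$ minimizes $\Phi_t$. Thus
$\langle\nabla\Phi_t(w),\tfrac12(w^++w^-)-w\rangle\ge0$, and so
\[
\frac12\sum_\pm\Phi_t(w^\pm)\ge V(x,t)+\frac12\sum_\pm D(w^\pm).
\]
Combine this with \eqref{eq:loss} and \eqref{eq:gain}, and use
$(1-\eps)(1-6\eps)\ge1-7\eps$. We obtain
\[
\frac12\sum_\pm V(x\pm se_i,t-\theta)
\ge V(x,t)+(1-7\eps)\frac{s^2}{2}\Big(\kappa-\frac\Gamma n\Big).
\]
Finally, $\kappa-\Gamma/n\ge-(1+\eps)$ and $(1-7\eps)(1+\eps)\le1$.
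\end{proof}

To prove the theorem, start from $x=0$ and $t=t_0=1-11\eps$. Since $u_{t_0}$ is
even and convex, and $\omega\ge0$, we have $V(0,t_0)\ge Nu_{t_0}(0)$. As long as
$t>0$ and $V(x,t)<\infty$, apply Lemma~\ref{lem:step} and replace $(x,t)$ by
$(x\pm se_i,t-\theta)$, with the sign that gives the larger value of $V$.

Each step uses a new coordinate and so adds $s^2$ to $\|x\|_2^2$. Before each
step we have $t=t_0-\rho\|x\|_2^2/n>0$, whence
$\|x\|_2^2<nt_0/\rho\le(1-\eps)n$. After the step,
$\|x\|_2^2\le(1-\eps)n+s_1^2\le n$. Thus $x$ always has at most $n/s_0^2$ nonzero
entries. This number is at most $\eps n$, since $s_0\ge1/\eps$. So the lemma
remains applicable, and the process stops after finitely many steps.

If it stops with $V(x,t)=\infty$, then $(x+F)\cap I^N$ is empty and there is
nothing more to prove. Otherwise it stops with $t=0$. The quantity
$V(x,t)+\|x\|_2^2/2$ has never decreased, so
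\[
V(x,0)\ge Nu_{t_0}(0)-n/2 .
\]
This is \eqref{eq:interference}.\qed

\section{Minimax Error over the $\ell_1$ Ball}\label{sec:one}

\subsection{Main Result}

\begin{theorem}\label{thm:one}
Let $n,N\to\infty$ with $L=\log(N/n)\to\infty$, and put $r_1=\sqrt{2L/n}$. If
$L=o(\log n)$, then
\begin{equation}\label{eq:one}
d_1(n,N)=r_1\,(1+o(1)),\qquad R_1(n,N)=r_1\,(1+o(1)).
\end{equation}
More precisely, the following hold for every fixed $\zeta\in(0,1)$.

\smallskip\noindent{\bf Least Favorable Objects.} Suppose $L=o(\log n)$. For all
large $n$ and every $A\in\R^{n\times N}$, there are $z\in B_1^N\cap\ker A$ and a
set $S$ of at most $\zeta n/L$ coordinates such that
$\|z_S\|_2\ge(1-\zeta)r_1$.

\smallskip\noindent{\bf Minimax Matrix.} Suppose only that $L=o(n)$. If
$A\sim\Gauss(n,N)$, then
\[
\prob\big\{R_1(A)\le(1+\zeta)r_1\big\}\to1 .
\]
\end{theorem}

Since $d_1(A)\le R_1(A)$, the last two statements imply \eqref{eq:one}.

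\subsection{Interpretation}

In the regime of \eqref{eq:one}, no construction, algebraic or otherwise,
improves on Gaussian sampling by a constant factor. Choosing the rows of $A$ one
after another, as deterministic functions of the earlier measurements, does not
help either. Indeed, let $A$ be the matrix that such a scheme produces when every
measurement is zero. The scheme cannot distinguish $z$ from $-z$ for
$z\in\ker A$.

The theorem also gives a converse for stable sparse recovery. Suppose that a pair
$(A,\hx)$ satisfies
\[
\|\hx(Ax)-x\|_2\le\frac{C}{\sqrt k}\min_{x'\ k\text{-sparse}}\|x-x'\|_1
\qquad\text{for all }x .
\]
Then $R_1(A)\le C/\sqrt k$. In the regime of \eqref{eq:one} it follows that
$n\ge(2-o(1))\,C^{-2}\,k\log(N/n)$.

The rule that attains $R_1(A)$ maps $y$ to the center of the smallest Euclidean
ball containing $\{x\in B_1^N:Ax=y\}$. We make no claim that it can be computed
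efficiently.

\subsection{Proof of Theorem \ref{thm:one}: Lower Bound}

We specialize Theorem~\ref{thm:interference} to the box barrier.

\begin{lemma}\label{lem:box}
Let $0<\tau<\tau'$, $\beta\ge1$, $0<\eps\le1/12$ and $K=\max\{1,2\tau\}$. Suppose
that \eqref{eq:scales} holds with $p=1$, and that
\begin{equation}\label{eq:box}
\E\big(\sqrt{1-11\eps}\,|Z|-\tau'\big)_+^2>\frac nN+2e^{-\beta(\tau'-\tau)} .
\end{equation}
Then for every $A\in\R^{n\times N}$ there are $z\in B_1^N\cap\ker A$ and a set
$S$ with $|S|\le\eps^2n/K^2$ and $\|z_S\|_2>\tau/\sqrt n$.
\end{lemma}

\begin{proof}
Define $u\in\cU_\beta$ by $u(0)=u'(0)=0$ and
$u''(a)=\min\{1,e^{\beta(|a|-\tau')}\}$. Integrating twice gives
\[
u(a)\ge\tfrac12(|a|-\tau')_+^2\quad\text{for all }a,\qquad
u(a)\le e^{-\beta(\tau'-\tau)}\quad\text{for }|a|\le\tau .
\]
Apply Theorem~\ref{thm:interference} to the row space $F$ of $A$, with
$I=[-\tau,\tau]$ and $\omega=0$. Let $x$ be the resulting vector and $S$ its
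support, so that $|S|\le n/s_0^2=\eps^2n/K^2$.

By \eqref{eq:box}, no $w\in I^N$ satisfies \eqref{eq:interference}. Hence $x+F$
does not meet $I^N$. By \eqref{eq:duality}, some $z\in B_1^N\cap\ker A$ has
$\tau<\langle x,z\rangle\le\sqrt n\,\|z_S\|_2$.
\end{proof}

Fix $a=1-\zeta$ and $b\in(a,1)$. Choose $\eps\in(0,1/12]$ so small that
$b^2<1-11\eps$ and $\eps^2\le8a^2\zeta$. Put
\[
\tau=a\sqrt{2L},\qquad\tau'=b\sqrt{2L},\qquad\beta=\frac{\sqrt{2L}}{b-a} .
\]
The right side of \eqref{eq:box} equals $e^{-L}+2e^{-2L}$. By \eqref{eq:m}, the
left side equals
\[
\exp\Big\{-\Big(\frac{b^2}{1-11\eps}+o(1)\Big)L\Big\}.
\]
So \eqref{eq:box} holds for large $L$.

For large $L$ we have $K=2\tau$ and $K\beta=4aL/(b-a)$. The right side of
\eqref{eq:scales} is therefore $O(L)$, while the left side is
$\frac12\log n-\log L-O(1)$. So \eqref{eq:scales} holds for large $n$ when
$L=o(\log n)$. Lemma~\ref{lem:box} now gives $\|z_S\|_2>ar_1$, with
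$|S|\le\eps^2n/(8a^2L)\le\zeta n/L$.\qed

\subsection{Proof of Theorem \ref{thm:one}: Upper Bound}

Write $r=r_1$. The assumptions give $r\to0$ and $r^{-2}=o(n)$. We must show that
every set $\{x\in B_1^N:Ax=y\}$ lies in a ball of radius about $r$. The first
lemma reduces this to a statement about a bounded number of points.

\begin{lemma}\label{lem:sample}
Let $X\subset\R^N$ be nonempty and compact, and let $M\ge2$ be an integer.
Suppose that for all $x^1,\dots,x^M\in X$ there is $b\in\R^N$ with
$M^{-1}\sum_l\|x^l-b\|_2\le\varrho$. Then $X$ lies in a ball of radius
$\varrho\,(\sqrt M+1)/(\sqrt M-1)$.
\end{lemma}

\begin{proof}
Translate so that the smallest ball containing $X$ is centered at $0$. We may
assume that its radius $R$ is positive. By minimality, $0$ is in the convex hull
of $\{x\in X:\|x\|_2=R\}$, so this set carries a probability distribution with
mean zero. The average $\bar x$ of $M$ independent samples has
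$\E\|\bar x\|_2^2=R^2/M$. Fix samples $x^1,\dots,x^M$ with
$\|\bar x\|_2\le R/\sqrt M$, and let $b$ be as in the hypothesis. Then
$\|b\|_2\le R+\varrho$, and
\[
R\varrho\ge\frac1M\sum_l\langle x^l-b,x^l\rangle=R^2-\langle b,\bar x\rangle
\ge R^2-\frac{(R+\varrho)R}{\sqrt M} .
\]
Rearranging gives the claim.
\end{proof}

A \emph{pattern} $\pi=(T;g_1,\dots,g_J)$ consists of a set
$T\subset\{1,\dots,N\}$ and nonzero vectors $g_i\in\{0,\pm1\}^N$, whose supports
$C_i$ are disjoint from each other and from $T$. We allow $T=\emptyset$ and
$J=0$. The size of the pattern is $k(\pi)=|T|+\sum_i|C_i|$.

Let $U$ be the matrix whose columns are the vectors $e_j$, $j\in T$, in
increasing order, followed by $g_1/\|g_1\|_2,\dots,g_J/\|g_J\|_2$. These columns
are orthonormal. Factor $AU=QW$ as in (G3), and let $\xi_i$ be column number
$|T|+i$ of $W-\mathrm{Id}$. The norm $\|\xi_i\|_2$ is unchanged if we delete
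$g_{i+1},\dots,g_J$ from the pattern. We write $A_T$ for the submatrix of $A$
with columns in $T$.

\begin{lemma}\label{lem:patterns}
Fix $J_0,K_0\ge1$. There is a deterministic sequence $\nu=\nu_n\to0$ such that,
with probability tending to one, every pattern with $J\le J_0$ and
$k(\pi)\le K_0/r^2$ satisfies
\begin{equation}\label{eq:patterns}
\Big(\sum_{i=1}^J\|\xi_i\|_2^2\Big)^{1/2}\le r\sqrt{k(\pi)}+\nu,
\end{equation}
and also $\sigma_{\min}(A_T)\ge1-r\sqrt{|T|}-\nu$ if $T\ne\emptyset$.
\end{lemma}

\begin{proof}
Let $k_*=K_0/r^2=o(n)$. For $1\le k\le k_*$, the number of patterns of size $k$
with $J\le J_0$ is at most
\[
\binom Nk(2J_0+1)^k\le\exp\Big\{kL+k\log\frac{e(2J_0+1)n}{k}\Big\}
\le\exp\Big\{\frac n2\big(r^2k+\nu_0^2\big)\Big\},
\]
where $\nu_0^2=(2k_*/n)\log\big(e(2J_0+1)n/k_*\big)\to0$.

For a fixed pattern, $AU$ has iid $\normal(0,1/n)$ entries. Use (G3), and
represent each $\chi$ variable as the length of an independent Gaussian vector.
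This exhibits the left side of \eqref{eq:patterns}, in distribution, as an
$n^{-1/2}$-Lipschitz function of a standard Gaussian vector. Since
$|W_{aa}-1|\le|W_{aa}^2-1|$, its second moment is at most
\[
\nu_1^2=J_0\Big(\frac{k_*}{n}+\frac{k_*^2}{n^2}+\frac2n\Big)\to0 .
\]
Likewise, $1-\sigma_{\min}(A_T)$ is an $n^{-1/2}$-Lipschitz function of a
standard Gaussian vector, with mean at most $\nu_1$.

Apply (G1) with $t=r\sqrt k+\nu_0+n^{-1/4}$, using only the patterns with $J=0$
for the singular value bound. A union bound shows that both conclusions hold
with $\nu=\nu_0+\nu_1+n^{-1/4}$, except with probability at most
$2k_*e^{-\sqrt n/2}$.
\end{proof}

Fix an integer $M\ge2$ and $\eps\in(0,1/2)$. We work on the event of
Lemma~\ref{lem:patterns}, with
\[
J_0=\big\lceil(2M\eps^{-4}+1)^M\big\rceil,\qquad K_0=1+M\eps^{-2}.
\]
Let $x^1,\dots,x^M\in B_1^N$ have the same image $y$ under $A$. All $o(1)$ terms
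below are uniform in these points.

\medskip\noindent{\bf Reduction to a pattern.} Put $h_0=\eps^2r^2$ and
$h_1=\eps^{-2}r^2$, and let
\[
T=\Big\{j:\ \frac1M\sum_l|x_j^l|>h_1\Big\}.
\]
Write $x^l=x_T^l+\tilde x^l+f^l$, where $\tilde x^l$ is obtained from
$x^l_{T^c}$ by rounding each entry toward zero to a multiple of $h_0$. Let
$\mu_0,\mu_1,\mu_2$ be the averages over $l$ of $\|x_T^l\|_1$, $\|\tilde x^l\|_1$
and $\|f^l\|_1$. Then
\begin{equation}\label{eq:budget}
\mu_0+\mu_1+\mu_2\le1,\qquad h_1|T|\le\mu_0,\qquad
\|f^l\|_2\le\sqrt{h_0}=\eps r .
\end{equation}

Group the coordinates $j$ at which $(\tilde x_j^1,\dots,\tilde x_j^M)\ne0$
according to the value of this vector. Call the groups $C_1,\dots,C_J$. Since
$|\tilde x_j^l|\le Mh_1$, we have $J\le J_0$. Also
$|T|+\sum_i|C_i|\le1/h_1+M/h_0\le K_0/r^2$.

Let $\alpha_i^l$ be the value of $\tilde x^l$ on $C_i$, and let
$\bar\alpha_i=M^{-1}\sum_l|\alpha_i^l|$. Number the groups so that
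$h_1\ge\bar\alpha_1\ge\dots\ge\bar\alpha_J$. Let $g_i$ be the indicator vector of
$C_i$. For the resulting pattern,
\[
x^l=Uc^l+f^l ,
\]
where the last $J$ entries of $c^l$ are $\alpha_i^l\sqrt{|C_i|}$.

\medskip\noindent{\bf A common center.} Let $W_T$ be the leading
$|T|\times|T|$ block of $W$. It has the same singular values as $A_T$. Write
$W=\Lambda+\Xi$, where $\Lambda=\operatorname{diag}(W_T,\mathrm{Id}_J)$. The
first $|T|$ columns of $\Xi$ vanish, and the others are $\xi_1,\dots,\xi_J$.
Since $r\sqrt{|T|}\le\eps$, we have $\|\Lambda^{-1}\|\le(1-\eps-\nu)^{-1}$.

Put $b=U\Lambda^{-1}Q^Ty$, with $b=0$ if the pattern is empty. For every $l$ we
have $Q^Ty=\Lambda c^l+\Xi c^l+Q^TAf^l$. Hence
\begin{equation}\label{eq:center}
\|x^l-b\|_2\le\|f^l\|_2+\frac{\|\Xi c^l\|_2+\|Af^l\|_2}{1-\eps-\nu} .
\end{equation}

\medskip\noindent{\bf The rounded parts.} Let $k_m=|C_1|+\dots+|C_m|$. Apply
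\eqref{eq:patterns} to the pattern $(T;g_1,\dots,g_m)$. By Cauchy--Schwarz,
\[
\sum_{i\le m}\sqrt{|C_i|}\,\|\xi_i\|_2\le\sqrt{k_m}\big(r\sqrt{|T|+k_m}+\nu\big)
\le rk_m+r|T|+\nu\sqrt{K_0}/r .
\]
This holds for every $m\le J$, and the $\bar\alpha_i$ are nonincreasing.
Summation by parts gives
\begin{align}
\frac1M\sum_l\|\Xi c^l\|_2
&\le\sum_i\bar\alpha_i\sqrt{|C_i|}\,\|\xi_i\|_2
\le r\sum_i\bar\alpha_i|C_i|+h_1\big(r|T|+\nu\sqrt{K_0}/r\big)\notag\\
&\le r\,\big(\mu_1+\mu_0+o(1)\big).\label{eq:rounded}
\end{align}

\medskip\noindent{\bf The remainders.} Let
$k=\lceil\|f^l\|_1/h_0\rceil$, which is at most $K_0/r^2$ for large $n$. The
vector $f^l/h_0$ has $\ell_\infty$ norm at most $1$ and $\ell_1$ norm at most
$k$. It is therefore a convex combination of vectors $g\in\{0,\pm1\}^N$ with at
most $k$ nonzero entries. For each such $g\ne0$, inequality \eqref{eq:patterns}
for the pattern $(\emptyset;g)$ gives $\|Ag\|_2\le(1+\nu)\sqrt k+rk$. Since
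$h_0k\le\|f^l\|_1+h_0$,
\begin{equation}\label{eq:remainder}
\|Af^l\|_2\le(1+\nu)h_0\sqrt k+rh_0k\le r\,\big(\eps+\|f^l\|_1+o(1)\big).
\end{equation}

\medskip
Combining \eqref{eq:budget}--\eqref{eq:remainder}, we get
\[
\frac1M\sum_l\|x^l-b\|_2\le r\Big(\eps+\frac{1+\eps}{1-\eps}+o(1)\Big).
\]
Lemma~\ref{lem:sample} now applies to every nonempty set $\{x\in B_1^N:Ax=y\}$.
Taking $M$ large and $\eps$ small gives $R_1(A)\le(1+\zeta)r$ for all large $n$,
on an event whose probability tends to one.\qed

\section{Minimax Error over $\ell_p$ Balls, $1<p<2$}

\subsection{Main Result}

Let $\gamma_q=(\E|Z|^q)^{1/q}$. A LASSO estimate with penalty $\lambda$ is any
\[
\hx_\lambda(y)\in\arg\min_x\Big\{\frac12\|y-Ax\|_2^2+\lambda\|x\|_1\Big\}.
\]

\begin{theorem}\label{thm:p}
Fix $1<p<2$ and put $r_p=\gamma_qN^{1/q}/\sqrt n$. If $n/N\to0$ and $r_p\to0$,
then
\begin{equation}
d_p(n,N)=r_p\,(1+o(1)),\qquad R_p(n,N)=r_p\,(1+o(1)).
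\end{equation}

\noindent{\bf Minimax Matrix and Reconstruction.} Let $A\sim\Gauss(n,N)$ and
$\lambda=r_pL/\sqrt n$. For every fixed $\zeta>0$, with probability tending to
one,
\[
\sup_{x_0\in B_p^N}\|\hx_\lambda(Ax_0)-x_0\|_2\le(1+\zeta)\,r_p .
\]
\end{theorem}

\subsection{Interpretation}

Here $N$ may be a power of $n$. By Gluskin's estimate, $r_p\to0$ is exactly the
condition for the minimax error to tend to zero. The theorem thus covers every
regime with $n/N\to0$ in which consistent recovery is possible. For example,
with $p=4/3$ it says that the Kolmogorov $n$-width of the Euclidean ball in
$\ell_4^N$ is $(3N)^{1/4}n^{-1/2}(1+o(1))$ for $\sqrt N\ll n\ll N$.

In this range of $p$, the usual combination of Gaussian sampling and convex
optimization is asymptotically minimax, including the constant, among all
matrices and all reconstruction rules.

\subsection{Proof of Theorem \ref{thm:p}}

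\noindent{\bf Lower bound on $d_p(n,N)$.} Fix $0<\alpha<\gamma_q$. Choose
$\eps\in(0,1/12]$ small and $\tau$ large, so that
\begin{equation}\label{eq:choice}
B:=\E\big\{|\sqrt{1-11\eps}\,Z|^q\,\mathbf 1_{|Z|\le\tau}\big\}
>(\alpha+\eps)^q+\eps\alpha^q .
\end{equation}
Define $u$ by $u(0)=u'(0)=0$ and
\[
u''(a)=\min\Big\{1,\Big(\frac{\eps+|a|}{\tau}\Big)^{q-2}\Big\}.
\]
Then $u\in\cU_\beta$ with $\beta=\max\{1,(q-2)/\eps\}$. Put
$G=q(q-1)\tau^{q-2}$. Comparing second derivatives gives
\begin{equation}\label{eq:sandwich}
|a|^q\,\mathbf 1_{|a|\le\tau}\le G\,u(a)\le(\eps+|a|)^q .
\end{equation}

Use the power barrier $\omega(a)=\eps|a|^q/G$. The parameters $\eps$, $\beta$,
$K$ and $G$ do not depend on $n$ or $N$. Moreover $(s_1/s_0)^{2-p}$ is a constant
multiple of
\[
n^{1-p/2}(n/N)^{p-1}=\big(\sqrt n/N^{1/q}\big)^p ,
\]
which tends to infinity. So \eqref{eq:scales} holds for large $n$.

Let $A$ be any $n\times N$ matrix, with row space $F$, and let $x$ be given by
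Theorem~\ref{thm:interference}. Suppose that $d_p(A)\le\alpha N^{1/q}/\sqrt n$.
By \eqref{eq:duality}, some $w\in x+F$ has $N^{-1}\sum_j|w_j|^q\le\alpha^q$.
Minkowski's inequality, \eqref{eq:sandwich} and \eqref{eq:interference} give
\[
(\alpha+\eps)^q+\eps\alpha^q\ge\frac GN\sum_j\big[u(w_j)+\omega(w_j)\big]
\ge B-\frac{Gn}{2N} .
\]
This contradicts \eqref{eq:choice} once $n/N$ is small enough. Since
$\alpha<\gamma_q$ was arbitrary, $d_p(n,N)\ge(1-o(1))r_p$.

\medskip\noindent{\bf Upper bound on $R_p(n,N)$.} Write $r=r_p$. The assumptions
give $L\to\infty$ and $L=O(\log n)$. Let $k=\lceil n/L^3\rceil$. Then
\[
k^{1/2-1/p}\le L^{3/2}n^{1/q-1/2}=\gamma_q^{-1}L^{3/2}e^{-L/q}\,r=o(r),
\qquad\lambda\sqrt k=o(r).
\]
With probability tending to one, $A$ has the following two properties.
\begin{enumerate}
\item[(a)] Every $f\in B_p^N$ with $\|f\|_2\le k^{1/2-1/p}$ satisfies
$\|Af\|_2\le r'$, where $r'=r+2k^{1/2-1/p}$. This is the first part of (G2) with
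$t=1$, since $\ell_*(B_p^N)=\E\|g\|_q\le\gamma_qN^{1/q}$.
\item[(b)] Every $z$ with $\|z\|_1\le(\sqrt n/L)\|z\|_2$ satisfies
$\|Az\|_2\ge(1-o(1))\|z\|_2$. This is the second part of (G2) with $t=n^{-1/4}$.
Indeed, \eqref{eq:width} and \eqref{eq:m}, with threshold $2\sqrt L$, bound the
relevant value of $\ell_*/\sqrt n$ by $2L^{-1/2}+e^{-L/2}$.
\end{enumerate}

Given $x_0\in B_p^N$, write $x_0=x^\sharp+f$, where $x^\sharp$ keeps the $k$
entries of largest modulus. Then $\|f\|_\infty\le k^{-1/p}$ and
$\|f\|_2^2\le\|f\|_\infty^{2-p}\le k^{1-2/p}$, so (a) applies to $f$.

Put $z=\hx_\lambda-x^\sharp$. The optimality condition for the LASSO says that
$\lambda^{-1}A^T(Af-Az)$ is a subgradient of $\|\cdot\|_1$ at $\hx_\lambda$.
Therefore
\[
\langle Af-Az,Az\rangle\ge\lambda\big(\|\hx_\lambda\|_1-\|x^\sharp\|_1\big)
\ge\lambda\big(\|z\|_1-2\sqrt k\,\|z\|_2\big),
\]
and so
\begin{equation}\label{eq:basic}
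\|Az\|_2^2+\lambda\|z\|_1\le r'\|Az\|_2+2\lambda\sqrt k\,\|z\|_2 .
\end{equation}

Suppose that $\|z\|_2\ge r$. For large $n$, \eqref{eq:basic} gives
\[
\lambda\|z\|_1\le(r')^2/4+2\lambda\sqrt k\,\|z\|_2\le r\|z\|_2 .
\]
By the choice of $\lambda$, property (b) applies to $z$. Then \eqref{eq:basic}
yields $\|Az\|_2\le r'+o(r)$, and hence $\|z\|_2\le(1+o(1))r$. In all cases,
\[
\|\hx_\lambda-x_0\|_2\le\|z\|_2+\|f\|_2\le(1+o(1))\,r ,
\]
uniformly in $x_0$. Together with $d_p(n,N)\le R_p(n,N)$, this proves the
theorem.\qed

\section{Fixed Undersampling Ratio and Sections of $\ell_1^N$}\label{sec:fixed}

\subsection{Main Result}

For $\delta\in(0,1)$, let $\tau_0(\delta)$ be the unique solution of
$\m(\tau)=\delta$.

\begin{theorem}\label{thm:fixed}
If $n,N\to\infty$ with $n/N\to\delta\in(0,1)$, then
\begin{equation}\label{eq:fixed}
\tau_0(\delta)\le\liminf\sqrt n\,d_1(n,N)\le\limsup\sqrt n\,d_1(n,N)
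\le\inf_{\tau>\tau_0(\delta)}\frac{\tau}{1-\sqrt{\m(\tau)/\delta}} .
\end{equation}
As $\delta\to0$, the squares of both outer terms are
$2\log(1/\delta)+O(\log\log(1/\delta))$.
\end{theorem}

The upper bound is Gordon's \cite{Gor88}, and is included for comparison.

\subsection{Interpretation}

The number $\tau_0(\delta)$ already appears in \cite[Lemma 3.1]{DJMM11}. There,
the state evolution map for the LASSO has slope $\m(\tau)/\delta$ at infinity,
and $\tau_0(\delta)$ is the threshold at which this slope equals one.
Theorem~\ref{thm:fixed} shows that this quantity, which comes from the study of
one algorithm on one random ensemble, bounds the kernel radius of every matrix.

Define the distortion of a subspace $E\subset\ell_1^N$ as
$\max_{0\ne z\in E}\sqrt N\|z\|_2/\|z\|_1$. The least distortion in codimension
$n$ is $\sqrt N\,d_1(n,N)$. Let $N\to\infty$ with $n/N\to\delta$, and then let
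$\delta\to0$. By Theorem~\ref{thm:fixed}, the least distortion is
\[
\sqrt{\frac{2\log(1/\delta)}{\delta}}\,
\Big\{1+O\Big(\frac{\log\log(1/\delta)}{\log(1/\delta)}\Big)\Big\},
\]
and a random subspace attains it to this accuracy.

\subsection{Proof of Theorem \ref{thm:fixed}}

\noindent{\bf Lower bound.} Let $0<\tau<\tau'<\tau_0(\delta)$, so that
$\m(\tau')>\delta$. Fix $\eps$ small and $\beta$ large enough that
\eqref{eq:box} holds for all large $n$. With these parameters fixed,
\eqref{eq:scales} also holds for all large $n$. Lemma~\ref{lem:box} gives
$\sqrt n\,d_1(n,N)\ge\tau$.

\medskip\noindent{\bf Upper bound.} Let $\tau>\tau_0(\delta)$ and
$0<c<(1-\sqrt{\m(\tau)/\delta})/\tau$. By (G2) and \eqref{eq:width}, with
probability tending to one the kernel of $A\sim\Gauss(n,N)$ contains no unit
vector of $\ell_1$ norm at most $c\sqrt n$. On this event
$\sqrt n\,d_1(A)\le1/c$.

\medskip\noindent{\bf Small $\delta$.} Write $L=\log(1/\delta)$. By
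\eqref{eq:m}, $\tau_0(\delta)^2=2L-3\log L+O(1)$. On the right of
\eqref{eq:fixed}, choose $\tau$ with $\m(\tau)=\delta/L^2$. The square of the
resulting bound is $\tau^2/(1-1/L)^2=2L+\log L+O(1)$.\qed

\section{Discussion}

\subsection{Comparison with Earlier Work}\label{sec:previous}

Kashin \cite{Kas77} used random subspaces to bound these widths from above. The
correct order was established by Garnaev and Gluskin \cite{GG84} for $p=1$, and
by Gluskin \cite{Glu81,Glu83} for $1<p<2$. Their relevance to compressed sensing
was pointed out in \cite{Don06,CT06}. Gordon's inequalities give good constants
for Gaussian matrices, and Rudelson and Vershynin \cite{RV08} brought them into
sparse recovery.

The earlier lower bounds for $p=1$ rest on packing and volume arguments. Carl and
Pajor \cite{CP88} pass through entropy numbers. Foucart, Pajor, Rauhut and Ullrich
\cite{FPRU10} pack sparse vectors in the quotient space. Their proof gives the
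constant $0.16$, approximately, in place of our $\sqrt2$. It has the advantage
of covering all $n<N$, and also $p<1$. The bound in
\cite[Section 10.3]{DJMM11} has constant $(4e)^{-1/2}\approx0.30$ and concerns
Gaussian matrices only. Recent comparisons of random and optimal sections, such
as \cite{HPS21,GLTV26}, treat much more general bodies but do not identify
leading constants. We know of no earlier determination of the asymptotic
constant of $d_p(n,N)$ as $n/N\to0$, for any $1\le p<2$, in a regime where the
width tends to zero.

Several ingredients of our proofs have precedents. Gluskin's lower bound for
$q<\infty$ combines uniform convexity with the trace of a projection.
Lemma~\ref{lem:leverage} is a weighted form of that trace argument, which also
underlies the Welch bound \cite{Wel74}. Selecting one coordinate at a time under
the control of a potential is in the spirit of \cite{BSS12}. Building an extremal
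vector from many orthogonal increments recalls Subag's algorithm for spin glasses
\cite{Sub21}. Comparing a martingale with Brownian motion through convex test
functions is a classical device, used in convex geometry in \cite{EL14,PP26}.
Lemma~\ref{lem:sample} uses Maurey's empirical method \cite{Pis81}, and
\eqref{eq:basic} is the usual basic inequality for the LASSO \cite{BRT09}. What
yields the sharp constant here is the exact cancellation between leverage and
heat flow in Lemma~\ref{lem:step}, together with the averaging over spike heights
in \eqref{eq:average}.

\subsection{Uniform and Fixed-Object Guarantees}

Formula \eqref{eq:preview1} has the same value as the LASSO formula of
\cite{DJMM11} for $p=1$, but the two statements concern different games. In
\cite{DJMM11} the object is fixed first, and the error is averaged over a
Gaussian matrix. Here the object is chosen with knowledge of the matrix, as in
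the theory of widths. Our upper bound thus attains the same error under a more
demanding criterion, with a different reconstruction rule. Our lower bound says
nothing about the best error in the fixed-object game.

\subsection{About the Condition $N=n^{1+o(1)}$}

This condition is used only to verify \eqref{eq:scales} when $p=1$. The available
spike heights span a range of about $\frac12\log n$ on the logarithmic scale.
Coordinates that escape the quadratic estimate are charged an extra factor
$K\beta\asymp\log(N/n)$. The argument needs the first quantity to dominate the
second. For $1<p<2$ the factor $K\beta$ stays bounded, and no such restriction
arises.

We expect \eqref{eq:preview1} to hold whenever $N/n\to\infty$ and
$\log(N/n)=o(n)$, but in that generality we have proved only the upper bound.
The exact value of the width at fixed $\delta$, and the sharp constant for
$0<p<1$, are also left open.

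\end{document}
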